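\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\D}{\mathrm{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Nil}{\mathcal{N}}
\newcommand{\Rad}{\mathcal{R}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\hom}{\mathcal{H}om}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\REnd}{\operatorname{REnd}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Spec}{\operatorname{Spec}}
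\newcommand{\re}{\operatorname{Re}}
\newcommand{\pH}{{}^pH}
\newcommand{\git}{/\!/}

\title{Purity and formality for sheaves with nilpotent micro-support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a pure complex of Hodge modules on a smooth complex algebraic stack. We give a condition on the micro-support of $M$ under which $\Ext^\cdot(M,K)$ is pure for every pure complex $K$, and every integral transform of $M$ by a pure kernel is pure. The derived category generated by the summands of $M$ is then equivalent to a category of dg-modules over their extension algebra, with differential $0$. The condition holds for sheaves with nilpotent micro-support on $\Bun_G$, for any connected reductive group $G$, and we also prove that the periods of these sheaves along connected reductive spherical subgroups are pure. It holds for all equivariant sheaves when $G$ acts with finitely many orbits on a smooth affine variety or a flag variety, which gives the conjecture of Soergel and Lunts for these actions.
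\end{abstract}
\maketitle

\section{Introduction}
This paper gives a condition on the micro-support of a family of sheaves which forces the derived category they generate to be determined by their extension algebra. Let $\X$ be a smooth complex algebraic stack and $\D(\X)$ its derived category of sheaves of $\C$-vector spaces. The main examples are a quotient $[X/G]$, which gives the equivariant derived category of~\cite{BL}, and the stack $\Bun_G$ of $G$-bundles on a curve.

A constructible complex $M$ has a micro-support $SS(M)$, a closed cone in $T^*\X$. We call such a cone \emph{$\Theta$-proper} if it is stratified by the attracting sets of flows which dilate the covectors, and the limit loci have proper moduli spaces (definition~\ref{def:proper}). On a variety, only a compact part of the zero section can have this property. On a stack the automorphisms may compensate the dilation, and we will see that nilpotent cones are $\Theta$-proper.

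By a pure complex we mean a pure complex of Hodge modules, and $M_\C$ denotes the underlying complex of sheaves. On a stack which is not quasi-compact, a direct image is a projective limit, and its purity is understood as in definition~\ref{def:pure}.

\begin{theorem}\label{thm1}
Let $M$ be a pure complex of weight $0$ on a smooth stack $\X$, with $SS(M)$ $\Theta$-proper.

(i) Let $S$ be a smooth variety and $p$, $q$ the projections from $\X\times S$ to $\X$ and $S$. For every pure complex $K$ of weight $w$ on $\X\times S$, the direct image $q_*\hom(p^*M,K)$ is pure of weight $w$. In particular, for $S$ a point, $\Ext^n(M,K)$ is pure of weight $n+w$.

(ii) Let $L_\alpha$ be finitely many shifts of direct summands of $M_\C$. Set $L=\bigoplus L_\alpha$, $\E=\Ext^\cdot(L,L)$ and $\E_\alpha=\Ext^\cdot(L,L_\alpha)$, with differential $0$. Then $\D(\X)\langle L_\alpha\rangle$ and $\D_\E\langle\E_\alpha\rangle$ are equivalent, and $L_\alpha$ corresponds to $\E_\alpha$.
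\end{theorem}

Part (i) is a decomposition theorem with no properness assumption on $\X$ and no condition on the singularities of $K$. Some assumption on $SS(M)$ is needed even on a projective curve: (i) fails if $M$ is supported at a point where $K$ has non-trivial unipotent monodromy.

We give two families of examples. For a smooth $G$-variety $X$, we let $\Nil_X\subset T^*X$ be the set of common zeros of the $G$-invariant functions which are homogeneous of positive degree on the fibres.

\begin{theorem}\label{thm2}
Let $G$ be a connected reductive group and $X$ a smooth $G$-variety. Assume that $X$ is projective over an affine variety and that its tangent bundle is generated by global sections.

(i) If $M$, $K$ are pure equivariant complexes with $SS(M)\cap SS(K)\subset\Nil_X$, then the direct image of $\hom(M,K)$ by $[X/G]\to\Spec\O(X)^G$ is pure.

(ii) If $G$ has finitely many orbits in $X$, then for any closed $G$-stable $X'\subset X$ we have $\D^b_{G,c}(X')\simeq\D_\E\langle\E_\alpha\rangle$, where the $L_\alpha$ are the simple equivariant perverse sheaves on $X'$.
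\end{theorem}

For instance $X$ may be a representation, a smooth affine variety, a flag variety of any group containing $G$, or a product of these.

\begin{theorem}\label{thm3}
Let $C$ be a smooth connected projective curve, $G$ a connected reductive group, and $M$ a pure complex of weight $0$ on $\Bun_G$ whose micro-support consists of nilpotent Higgs bundles.

(i) $SS(M)$ is $\Theta$-proper, so that both parts of theorem~\ref{thm1} hold for $M$.

(ii) Let $H\subset G$ be a connected reductive spherical subgroup and $f:\Bun_H\to\Bun_G$ the induction map. Then $H^n(\Bun_H;f^!M)$ is pure of weight $n$, for all $n$.
\end{theorem}

The group in (ii) is $\Ext^n(f_!\Q,M)$, and $f_!\Q$ is the period sheaf of $G/H$ in the sense of Ben-Zvi, Sakellaridis and Venkatesh~\cite{BSV}. Thus (ii) is a purity theorem for geometric automorphic periods, in particular those of symmetric varieties. Its proof uses no form of Langlands duality.

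The problem of describing an equivariant derived category by an extension algebra comes from Soergel's work on Langlands parameters~\cite{So}. Soergel and Lunts~\cite{Lunts} conjectured such a description for reductive groups acting on projective varieties with finitely many orbits. It was obtained for toric varieties by Lunts, for complete symmetric varieties by Guillermou~\cite{Gu}, for Borel orbits on flag varieties by Schn\"urer~\cite{Sc}, for Soergel's parameter spaces by Soergel, Virk and Wendt~\cite{SVW}, and for toroidal group embeddings by Joshua~\cite{Jo}. These proofs rest on a detailed knowledge of the orbits, while ours uses none. Guillermou's theorem, which was our starting point, is also a case of theorem~\ref{thm1} (example~\ref{ex:sym}). We make no claim about the conjecture for arbitrary projective varieties, nor about simple perverse sheaves which are not summands of Hodge modules.

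Several ingredients are known. That purity implies formality is an idea of Deligne~\cite{De}; we use it in the form given by Cirici and Horel~\cite{CH}. Kirwan--Ness strata of the cotangent stack were applied to $\mathcal D$-modules by McGerty and Nevins~\cite{MN}. Purity theorems for stacks with a good moduli space are due to Davison~\cite{Da} and Kinjo~\cite{Ki}, and we use the latter. Richarz~\cite{Ri} showed that hyperbolic restriction commutes with nearby cycles for an invariant function; our main step concerns a function of non-zero weight. Finally, the special duality properties of nilpotent sheaves on $\Bun_G$ were studied in~\cite{AGKRRV}.

\medskip

All three theorems follow from one result on the functor $f^!$, theorem~\ref{thm:main}. This functor can only increase weights, and we have to show that it does not. We explain the argument for a closed embedding $i:Z\to Y$ and a complex $F$ of weights $\le0$.

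\smallskip
1) The complex $i^!F$ is the direct image of the microlocalisation of $F$, which lives on the conormal bundle $N^*$ and is supported in $SS(F)$. We build a version $\mu F$ of it from algebraic operations, so that it carries weights.

\smallskip
2) A stratification of $SS(F)\cap N^*$ by attracting sets expresses the cohomology of $\mu F$ in terms of its hyperbolic restrictions.

\smallskip
3) A flow which dilates the covectors also dilates the parameter of the deformation of $Y$ to the normal bundle. Hence its attracting set lies in the special fibre. By Braden's theorem we may then replace the direct image from the general fibre by the extension by zero, which has weights $\le0$.

\smallskip
4) The direct image from a stack with a proper good moduli space keeps this bound.

\medskip

Section~\ref{sec:prelim} contains recollections and the definition of $\Theta$-proper cones. Steps 1 to 4 are carried out in section~\ref{sec:main}. In section~\ref{sec:nilp} we prove that nilpotent cones are $\Theta$-proper. Section~\ref{sec:formal} deals with formality, and section~\ref{sec:end} concludes the proofs.

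\subsubsection*{Notations}
A variety is a separated scheme of finite type over $\C$; nilpotents play no role. Our stacks are increasing unions of a sequence of open substacks $[X/G]$, with $X$ a variety and $G$ connected reductive. All functors are derived. We refer to~\cite{KS} for micro-supports. On $[X/G]$ they are computed on $X$, and $T^*[X/G]$ is the quotient by $G$ of the zero set of the moment map. For a dg-algebra $\E$, $\D_\E$ is the derived category of right dg-modules. We write $\D\langle L_\alpha\rangle$ for the smallest full triangulated subcategory of $\D$ containing the $L_\alpha$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Weights}
We use Saito's mixed Hodge modules~\cite{Sa}, extended by Tubach~\cite{Tu} to stacks and to $\infty$-categories. Unless otherwise stated, a \emph{complex} is a complex of mixed Hodge modules, bounded on each quasi-compact open substack; its direct image to a variety may be only bounded below. The functor to sheaves commutes with the six operations and detects isomorphisms.

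A complex $A$ has weights $\le w$ if $\pH^nA$ has weights $\le n+w$ for all $n$, and similarly for $\ge w$. The functors $f^*$, and $f_!$ for representable $f$, preserve weights $\le w$. The functors $f^!$ and $f_*$ preserve weights $\ge w$. The twist $[2d](d)$ preserves both conditions.

\begin{definition}\label{def:pure}
Let $q:\Zc\to S$ be a map from a stack to a variety and $A$ a complex on $\Zc$. We say that $q_*A$ is pure of weight $w$ if every quasi-compact open $\Zc'\subset\Zc$ is contained in a quasi-compact open $\Zc''$ such that, for all $n$, the image of
\[
\pH^nq_*(A|_{\Zc''})\to\pH^nq_*(A|_{\Zc'})
\]
is pure of weight $n+w$.
\end{definition}

For $\Zc$ quasi-compact this is the usual notion. For $S$ a point it implies that $H^n(\Zc;A)$ is a projective limit of pure Hodge structures of weight $n+w$.

Kinjo proves that, for a stack of finite type with affine diagonal, the direct image to a good moduli space preserves purity and weight (\cite{Ki}, theorem~1.1). The same holds for proper maps of algebraic spaces. A bounded complex of weights $\le0$ is a finite extension of pure complexes of weights $\le0$, so we obtain:

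\begin{lemma}\label{lem:kinjo}
Let $q:[B/G]\to S$ be a map to a variety. If $[B/G]$ has a good moduli space which is proper over $S$, then $q_*$ preserves weights $\le0$.
\end{lemma}

\subsection{Hyperbolic restriction}
Let $\lambda$ be an action of $\Gm$ on a variety $X$ which is smooth, or locally closed and stable in a smooth one. We denote by $X^0$ the fixed locus. We denote by $X^+$ and $X^-$ the attractor and the repeller, which parameterise the points such that $\lambda(z)x$ has a limit for $z\to0$ and for $z\to\infty$. We have natural maps $a^\pm:X^\pm\to X$ and limit maps $p^\pm:X^\pm\to X^0$. We set $h_\lambda=p^+_*\,a^{+!}$. Braden's theorem (\cite{Br}, theorem~1) says that, for $X$ smooth and $A$ equivariant for $\lambda$,
\begin{equation}\label{eq:braden}
h_\lambda(A)\simeq p^-_!\,a^{-*}A .
\end{equation}
The morphism is built from adjunctions, so~\eqref{eq:braden} holds for Hodge modules, and equivariantly for any group commuting with $\lambda$. It shows that $h_\lambda$ preserves weights $\le0$. By base change $h_\lambda$ commutes with direct images by equivariant closed embeddings.

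\subsection{$\Theta$-proper cones}\label{sec:theta}
We always let $\Gm$ act on covectors by
\[
z\cdot\xi=z^{-1}\xi,
\]
so that they are dilated when $z\to0$.

We recall the notion of $\Theta$-stratum from~\cite{HL}. Let $\Theta=[\A^1/\Gm]$. A connected $\Theta$-stratum of a stack $\mathcal U$ is a component of $\Map(\Theta,\mathcal U)$ which is embedded as a closed substack by evaluation at $1$. Its centre is the corresponding component of $\Map(B\Gm,\mathcal U)$. For $\mathcal U=[U/G\times\Gm]$ it has the following description (\cite{HL}, \S1.4). There are a cocharacter $\lambda=(\lambda_0,c)$ of $G\times\Gm$ and a component $B$ of the fixed locus of $\lambda$ in $U$, with attractor $B^+$, such that the stratum is the image of a closed embedding
\begin{equation}\label{eq:stratum}
G\times^{P_\lambda}B^+\to U .
\end{equation}
Here $P_\lambda\subset G$ is the parabolic subgroup attracted by $\lambda_0$. We denote by $G_\lambda$ the centraliser of $\lambda_0$; the centre is then $[B/G_\lambda\times\Gm]$. The integer $c$ only depends on the stratum and the map $\mathcal U\to B\Gm$.

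\begin{definition}\label{def:proper}
Let $\Lambda$ be a stack with a $\Gm$-action and an invariant map to a variety $S$. A \emph{positive stratum} of $\Lambda$ is the inverse image of a connected $\Theta$-stratum of $[\Lambda/\Gm]$ with $c>0$, whose centre has a good moduli space proper over $S$.

We say that $\Lambda$ is \emph{$\Theta$-proper over $S$} if, for every quasi-compact open $\Lambda'\subset\Lambda$, there is a chain of quasi-compact $\Gm$-stable open substacks
\[
\emptyset=\Lambda_0\subset\Lambda_1\subset\dots\subset\Lambda_m,\qquad \Lambda'\subset\Lambda_m,
\]
such that each $\Lambda_l\setminus\Lambda_{l-1}$ is a positive stratum of $\Lambda_l$. We omit $S$ when it is a point.
\end{definition}

A $\Theta$-stratum cuts $\Theta$-strata on a closed substack, and the centres are closed in the original one. Hence a closed $\Gm$-stable substack of a $\Theta$-proper stack is $\Theta$-proper. If $\Lambda$ is $\Theta$-proper, then $\Lambda\times S$ is $\Theta$-proper over $S$.

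For $c\ne0$ the group $G_\lambda\times\Gm$ is generated by $G_\lambda$ and the image of $\lambda$, which acts trivially on $B$. So a good quotient of $B$ by $G_\lambda\times\Gm$ is also a good quotient by $G_\lambda$. Thus, for a positive stratum, lemma~\ref{lem:kinjo} applies to $[B/G_\lambda]\to S$.

\section{Weights of the extraordinary inverse image}\label{sec:main}

Let $f:\Zc\to\Y$ be a morphism of smooth stacks which is schematic, separated and of finite type. For a complex $F$ on $\Y$ we set
\[
\Lambda_f(F)=\{(x,\xi)\in\Zc\times_\Y T^*\Y;\ \xi\in SS(F),\ {}^tdf_x(\xi)=0\}.
\]
The result of this section is the following.

\begin{theorem}\label{thm:main}
Let $q:\Zc\to S$ be a map to a variety and $F$ a pure complex of weight $w$ on $\Y$. If $\Lambda_f(F)$ is $\Theta$-proper over $S$, then $q_*f^!F$ is pure of weight $w$.
\end{theorem}

We prove it in section~\ref{sec:proofmain}, after three lemmas on microlocalisation.

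\subsection{Light complexes}
As a substitute for the Fourier transform we keep the value of the phase as an extra variable $s\in\A^1$, and we neglect the complexes which do not depend on $s$. This is the device of exponential Hodge structures~\cite{KoS}. A map $g$ and the map $g\times\mathrm{id}_{\A^1}$ are denoted by the same letter.

\begin{definition}
A complex on $\X\times\A^1$ is \emph{constant} if it is an inverse image from $\X$. It is \emph{light} if it is a finite iterated extension of constant complexes and complexes of weights $\le0$.
\end{definition}

For the projection $r$ to $\X$, a complex $A$ is constant if and only if $r^*r_*A\to A$ is an isomorphism. So constant complexes form a triangulated subcategory, and constancy can be checked on the underlying sheaves. We will use the following facts.
\begin{itemize}
\item[(a)] The functors $g^*$, $g^!$, $g_*$, $g_!$ preserve constant complexes, by base change.
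\item[(b)] If a morphism has a constant cone and its target is light, then its source is light.
\item[(c)] If $A$ is light on $S\times\A^1$, then any subquotient of $\pH^nA$ supported in $S\times\{0\}$ has weights $\le n$. Indeed, a simple subquotient of $\pH^nA$ either has weight $\le n$ or is constant.
\end{itemize}

\subsection{Microlocalisation}
Let $i:Z\to Y$ be a closed embedding of smooth $G$-varieties, with normal bundle $\pi:N\to Z$ and conormal bundle $\tau:N^*\to Z$. Let $t:\tilde Y\to\A^1$ be the deformation to the normal cone, with the inclusions
\[
k:N=t^{-1}(0)\to\tilde Y,\qquad j:Y\times\Gm=t^{-1}(\Gm)\to\tilde Y .
\]
The group $\Gm$ acts on $\tilde Y$, by $z\cdot(y,t)=(y,z^{-1}t)$ on $Y\times\Gm$ and by $z\cdot v=zv$ on $N$. This action commutes with $G$, and the pairing $\langle\,,\rangle:N\times_ZN^*\to\A^1$ is invariant under $G\times\Gm$.

For a complex $F$ on $[Y/G]$ we set $\tilde F=F\boxtimes\Q_{\Gm}$ and $\nu F=k^*j_*\tilde F[-1]$. We have a distinguished triangle
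\begin{equation}\label{eq:triangle}
k_*\nu F\to j_!\tilde F\to j_*\tilde F\xrightarrow{+1}.
\end{equation}
For a complex $A$ on a vector bundle $V$ we define a complex on $V^*\times\A^1$ by
\[
\Rad_V(A)=(\mathrm{pr}_2,\langle\,,\rangle)_!\,\mathrm{pr}_1^*A ,
\]
where $\mathrm{pr}_1$, $\mathrm{pr}_2$ are the projections of the fibre product of $V$ and $V^*$. The functor $\Rad_V$ preserves weights $\le0$. We set $\mu F=\Rad_N(\nu F)$. This complex on $N^*\times\A^1$ is equivariant for $G\times\Gm$, which acts trivially on $\A^1$.

\begin{lemma}\label{lem:integral}
We have $\tau_*\mu F\simeq\bigl(i^!F[-1]\oplus i^!F[-2](-1)\bigr)\boxtimes\Q_{\{0\}}$ on $[Z/G]\times\A^1$.
\end{lemma}
\begin{proof}
We apply~\eqref{eq:braden} twice to the inverse of the action of $\Gm$. On $N^*\times\A^1$ the attractor is the whole space and the repeller is $Z\times\A^1$. Hence $\tau_*\mu F$ is the restriction of $\mu F$ to $Z\times\A^1$, which is $\pi_!\nu F\boxtimes\Q_{\{0\}}$ by base change.

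On $\tilde Y$ the fixed locus is $Z$, the repeller is $N$, and the attractor is the closure $Z\times\A^1$ of $Z\times\Gm$. Since $j_*$ commutes with extraordinary inverse images, we get
\[
\pi_!k^*j_*\tilde F\simeq p^+_*a^{+!}j_*\tilde F\simeq i^!F\otimes R\Gamma(\Gm;\Q)\simeq i^!F\oplus i^!F[-1](-1).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:support}
The restriction of $\mu F$ to $(N^*\setminus SS(F))\times\A^1$ is constant.
\end{lemma}
\begin{proof}
This only concerns the underlying sheaves. The specialisation $\nu_ZF$ of~\cite{KS}, \S4.2, is the restriction to $N$ of the direct image of $\tilde F|_{Y\times\R_{>0}}$. Its Fourier--Sato transform $\mu_ZF$ has stalks
\[
(\mu_ZF)_\xi\simeq R\Gamma_c(H_\xi;\nu_ZF),\qquad H_\xi=\{v\in N_x;\ \re\langle v,\xi\rangle\le0\},\quad x=\tau(\xi),
\]
and is supported in $SS(F)$ (\cite{KS}, corollary~5.4.10).

The action of the unit circle gives a proper map $S^1\times t^{-1}(\R_{\ge0})\to\tilde Y$, which is a homeomorphism over $t\ne0$. Hence $\nu F[1]$ is the direct image of $\Q_{S^1}\boxtimes\nu_ZF$ by the action map $S^1\times N\to N$. It follows that $R\Gamma_c(H_\xi;\nu F[1])$ is the cohomology of a complex on $S^1$ whose stalks are the $(\mu_ZF)_{u\xi}$, $u\in S^1$.

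Let $\xi\notin SS(F)$. Since $SS(F)$ is $\C^*$-conic, these stalks vanish, and $R\Gamma_c(H_\xi;\nu F)=0$. The restriction of $\mu F$ to $\{\xi\}\times\A^1$ is $A=\xi_!(\nu F|_{N_x})$. It is equivariant for the dilations of $\A^1$, and $R\Gamma_c(\{\re s\le0\};A)=0$. For a conic complex this last group is the cocone of the restriction map from the stalk $A_0\simeq R\Gamma(\A^1;A)$ to the stalk $A_{-1}$. So this map is an isomorphism, and the cohomology sheaves of $A$ are constant. As this holds for every $\xi\notin SS(F)$ and $\A^1$ is contractible, the lemma follows (\cite{KS}, \S2.7).
\end{proof}

The next lemma is the place where the sign of $c$ is used.

\begin{lemma}\label{lem:key}
Let $\lambda=(\lambda_0,c)$ be a cocharacter of $G\times\Gm$ with $c>0$. If $F$ has weights $\le0$, then $h_\lambda(\mu F)$ is light, as a $G_\lambda$-equivariant complex.
\end{lemma}
\begin{proof}
1) We first show that $h_\lambda(\nu F)$ has weights $\le0$. For $y\in\tilde Y$ we have $t(\lambda(z)y)=z^{-c}t(y)$. Hence the attractor of $\lambda$ in $\tilde Y$ maps into $N$, so that $a^{+!}j_*=0$ and $h_\lambda(j_*\tilde F)=0$. By~\eqref{eq:triangle} we get $h_\lambda(\nu F)\simeq h_\lambda(j_!\tilde F)$. This has weights $\le0$ by~\eqref{eq:braden}.

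\smallskip
2) We now compare $h_\lambda$ with $\Rad$. The repellers $N^-$ and $N^{*-}$ are subbundles of the inverse images of $N$ and $N^*$ on $Z^-$. The fixed loci $N^0$ and $N^{*0}$ are dual bundles on $Z^0$. The limit map $N^{*-}\to Z^-\times_{Z^0}N^{*0}$ is a surjection of vector bundles, and its kernel $I$ is the annihilator of $N^-$. Indeed, these statements can be checked along the equivariant maps $\A^1\to Z$, over which $N$ is a sum of characters. Let $d$ be the rank of $I$, a locally constant function on $Z^0$. We set
\[
Q=N\times_ZN^{*-},\qquad Q'=(N\times_ZZ^-)\times_{Z^0}N^{*0},
\]
so that $Q\to Q'$ is a torsor under $I$. By~\eqref{eq:braden} and base change, $h_\lambda(\mu F)$ is the proper direct image of $\mathrm{pr}_1^*\nu F$ by
\[
Q\to Q'\times\A^1\to N^{*0}\times\A^1,
\]
where the last coordinate is the pairing. Note that $\mathrm{pr}_1^*\nu F$ is an inverse image from $Q'$. We cut $Q$ and $Q'$ in two parts, according to the component $v\in N$.

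On the open part where $v\notin N^-$, the form $\langle v,\cdot\rangle$ is non-zero on $I$. So $Q\to Q'\times\A^1$ is a bundle of affine spaces there, and the contribution of this part is constant.

On the closed part where $v\in N^-$, the pairing of $v$ and $\xi$ equals the pairing of their limits, by invariance. The contribution of this part is therefore
\[
\Rad_{N^0}(p^-_!a^{-*}\nu F)[-2d](-d)\simeq\Rad_{N^0}(h_\lambda(\nu F))[-2d](-d),
\]
which has weights $\le0$ by 1). Hence $h_\lambda(\mu F)$ is light.
\end{proof}

\subsection{Proof of theorem~\ref{thm:main}}\label{sec:proofmain}
After a shift we may assume $w=0$. The lower bound on the weights is automatic, so we prove the upper bound.

\smallskip
1) Let $\Zc'\subset\Zc$ be open and quasi-compact. We choose a chain $\Lambda_0\subset\dots\subset\Lambda_m$ as in definition~\ref{def:proper}, with $\Lambda_m$ containing the part of $\Lambda_f(F)$ over $\Zc'$. We choose a quasi-compact open $\Zc''$ containing $\Zc'$ and the image of $\Lambda_m$. Then $f(\Zc'')$ lies in an open substack $[Y/G]$ of $\Y$, and $\Zc''=[Z/G]$, $\Zc'=[Z'/G]$ for smooth varieties $Z'\subset Z$.

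We replace $Y$ by $Z\times Y$, the complex $F$ by its extraordinary inverse image, and $f$ by the graph embedding $i$. This changes neither $f^!F$ nor the weight of $F$. Over $\Zc''$ we now have $\Lambda_f(F)=[\Lambda/G]$, with $\Lambda=SS(F)\cap N^*$, and $\Lambda_l=[U_l/G]$ for open subsets $U_l\subset\Lambda$.

From now on all complexes are $G$-equivariant. For a locally closed $G$-stable subset $\iota:W\to N^*$, we denote by $\Phi(W)$ the direct image of $\iota^!\mu F$ from $[W/G]\times\A^1$ to $S\times\A^1$.

\smallskip
2) We claim that $\Phi(W)$ is light for $W=U_l\setminus U_{l-1}$. By~\eqref{eq:stratum} we have $[W/G]=[B^+/P_\lambda]$, for some $\lambda=(\lambda_0,c)$ with $c>0$. The map $[B^+/G_\lambda]\to[B^+/P_\lambda]$ is a bundle of affine spaces, say of dimension $e$. The map from $B^+$ to $S$ is $\lambda$-invariant, so it factors through $p^+:B^+\to B$. Hence $\Phi(W)[2e](e)$ is the direct image from $[B/G_\lambda]\times\A^1$ of the complex
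\[
A=p^+_*\,(B^+\to N^*)^!\,\mu F .
\]
Now $B$ is open in the fixed locus of $\Lambda$, and $B^+$ is its attractor in $\Lambda$, because $U_l$ is open and stable. Let $\kappa$ be the inclusion of $\Lambda$ in $N^*$. Then $A$ is the restriction to $B\times\A^1$ of $h_\lambda(\kappa_*\kappa^!\mu F)$. By lemma~\ref{lem:support} and (a), the morphism
\[
h_\lambda(\kappa_*\kappa^!\mu F)\to h_\lambda(\mu F)
\]
has a constant cone. So $A$ is light, by lemma~\ref{lem:key} and (b). The claim follows from (a) and lemma~\ref{lem:kinjo}, applied to $[B/G_\lambda]\times\A^1\to S\times\A^1$.

\smallskip
3) The set $\Omega=(N^*\setminus\Lambda)\cup U_m$ is open in $N^*$ and contains $N^*|_{Z'}$. The complex $\Phi(\Omega)$ is an iterated extension of the $\Phi(U_l\setminus U_{l-1})$ and of $\Phi(N^*\setminus\Lambda)$, which is constant. Hence it is light. The restriction morphism factors as
\[
\Phi(N^*)\to\Phi(\Omega)\to\Phi(N^*|_{Z'}).
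\]
By lemma~\ref{lem:integral}, this composite has as a direct summand the morphism
\[
q_*(f^!F|_{\Zc''})\to q_*(f^!F|_{\Zc'}),
\]
twisted by $[-2](-1)$ and placed on $S\times\{0\}$. By (c), the image of the latter morphism on $\pH^n$ has weights $\le n$. This proves the theorem. \qed

\section{Nilpotent cones}\label{sec:nilp}

In both propositions of this section we use the instability stratification for the group enlarged by $\Gm$, with a large character of $\Gm$.

\subsection{Varieties with a group action}

\begin{proposition}\label{prop:finite}
Let $G$ and $X$ be as in theorem~\ref{thm2}. Then $[\Nil_X/G]$ is $\Theta$-proper over $S=\Spec\O(X)^G$.
\end{proposition}
\begin{proof}
We choose a $G$-module $V_0$ containing $\Spec\O(X)$ as a closed subvariety, and a finite dimensional $G$-module $V_1^*$ of vector fields which generates the tangent bundle. A linearised ample bundle then gives an equivariant closed embedding
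\[
T^*X\subset\mathbf P(V_2)\times V,\qquad V=V_0\times V_1,
\]
where $\Gm$ acts on $V_1$ by $z^{-1}$. We set $\Gamma=G\times\Gm$ and fix an invariant rational norm on its cocharacters.

We twist $\O(1)$ by a character of $\Gm$ and consider the Kirwan--Ness stratification of $\Nil_X$ (see~\cite{HL2}, \S2.1, for varieties projective over an affine one). A point $y$ is placed according to the maximum of
\begin{equation}\label{eq:HM}
\frac{\ell(y,\lambda)+bc}{\|\lambda\|}
\end{equation}
over the $\lambda=(\lambda_0,c)$ such that $\lim_{z\to0}\lambda(z)y$ exists. Here $\ell$ is the Hilbert--Mumford weight for $\O(1)$ and the integer $b$ is given by the twist. The points with a positive maximum form finitely many $\Theta$-strata, each closed in the complement of the higher ones, with the maximising $\lambda$ as cocharacter. Each centre is a semistable locus in the fixed set of $\lambda$, for the centraliser $\Gamma_\lambda$. So it has a good quotient, projective over $V^\lambda\git\Gamma_\lambda$. By Luna's theorem~\cite{Luna} this variety is finite over $V\git\Gamma=V_0\git G$. Thus the good quotient is proper over $S$.

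It remains to see that, for $b$ large, every maximum is positive and is reached with $c>0$. We have $|\ell(y,\lambda)|\le R\|\lambda\|$ for some constant $R$. Let $(v_0,v_1)$ be the image of $y\in\Nil_X$ in $V$. The $G$-invariant functions take the same values at $(v_0,v_1)$ and $(v_0,0)$. Hence the closed orbit in the closure of $G\cdot(v_0,v_1)$ lies in $V_0\times\{0\}$. By the Hilbert--Mumford criterion~\cite{Kempf}, some $\lambda_0$ sends $(v_0,v_1)$ to a limit in $V_0\times\{0\}$. Then $y$ has a limit under $(\lambda_0,1)$. Since $V$ has finitely many weights, $\|\lambda_0\|$ can be bounded independently of $y$. So, for $b$ large, the maximum of~\eqref{eq:HM} exceeds $R$ for all $y$, and this forces $c>0$.
\end{proof}

\begin{lemma}\label{lem:orbits}
If $G$ has finitely many orbits in a smooth variety $X$, then the union $\Lambda$ of the conormal bundles to the orbits is contained in $\Nil_X$.
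\end{lemma}
\begin{proof}
The set $\Lambda$ is isotropic and is the zero set of the moment map. An invariant function $\varphi$ on $T^*X$ Poisson commutes with the moment map, so its Hamiltonian flow preserves $\Lambda$. At a smooth point of $\Lambda$ the Hamiltonian field is thus tangent to $\Lambda$, and $d\varphi$ vanishes on the tangent space. Hence $\varphi$ is locally constant on $\Lambda$. It vanishes there if it is homogeneous of positive degree.
\end{proof}

\begin{example}\label{ex:sym}
Let $X$ be a smooth complete symmetric variety, as in~\cite{Gu}. Its tangent bundle need not be globally generated, but the orbits themselves give positive strata. By the description in~\cite{DP}, an orbit is of the form $O=G\times^{P_\lambda}B$. Here $B$ is an affine $G_\lambda$-orbit fixed by a cocharacter $\lambda_0$, and the weights of $\lambda_0$ on the normal bundle of $B$ in $X$ are negative. For $\lambda=(2\lambda_0,1)$, the attractor of $B$ in $\Lambda=\bigcup_O T^*_OX$ is $T^*_OX|_B$. So $T^*_OX$ is a positive stratum of the part of $\Lambda$ over any open union of orbits in which $O$ is closed, and the moduli space of its centre is a point. Hence $[\Lambda/G]$ is $\Theta$-proper, and theorem~\ref{thm1} gives back the main theorem of~\cite{Gu}.
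\end{example}

\subsection{Bundles on a curve}
Let $C$ be a smooth connected projective curve with canonical bundle $\omega$. We first recall the main theorem of Halpern-Leistner and Fernandez Herrero~\cite{HH}.

Let $\Gamma$ be a connected reductive group and $V$ a $\Gamma$-module. The stack $\M=\Map(C,[V/\Gamma])$ classifies pairs $(E,\phi)$ of a $\Gamma$-bundle and a section of $E(V)$. A filtration of $(E,\phi)$, that is, a map from $\Theta$ with this value at $1$, is given by a cocharacter $\lambda$ and a reduction $E_P$ of $E$ to the parabolic subgroup of $\lambda$, such that $\phi$ is a section of $E_P(V^{\lambda\ge0})$. We allow rational $\lambda$.

We fix a rational character $\chi$ and a faithful representation of $\Gamma$, with trace form $(\,,)$. We denote by $\lambda^\flat$ the rational character $(\lambda,\cdot)$, and we set
\[
\ell(\lambda,E_P)=\deg E_P(\lambda^\flat)+\chi(\lambda).
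\]
The theorem says that maximising $\ell/\|\lambda\|$ defines a $\Theta$-stratification of $\M$. We normalise the maximiser by $\ell=\|\lambda\|^2$, and take $\lambda=0$ at semistable points. The loci $\M_{\le\rho}=\{\|\lambda\|\le\rho\}$ are open, and $\{\|\lambda\|=\rho\}$ is a disjoint union of $\Theta$-strata of $\M_{\le\rho}$. Each connected stratum is of finite type. Its centre is a component of a semistable locus in $\Map(C,[V^\lambda/\Gamma_\lambda])$, and has a good moduli space proper over $V^\lambda\git\Gamma_\lambda$. Semistability of a point of the centre means that each of its filtrations $(\gamma,E_Q)$ satisfies
\begin{equation}\label{eq:semistable}
\ell(\gamma,E_Q)\le(\lambda,\gamma).
\end{equation}

\begin{proposition}\label{prop:curve}
Let $H$ be a connected reductive group and $V$ an $H$-module. Let $\Lambda$ be the stack of pairs $(E,\phi)$, where $E$ is an $H$-bundle on $C$ and $\phi$ a section of $E(V)\otimes\omega$ with values in the null cone of $V$. Then $\Lambda$ is $\Theta$-proper.
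\end{proposition}
\begin{proof}
We take $\Gamma=H\times\Gm$, with $\Gm$ acting on $V$ by $z^{-1}$. Then $[\Lambda/\Gm]$ is the closed substack of $\M$ where the twisting line bundle is isomorphic to $\omega$ and $\phi$ has values in the null cone. The varieties $V^\lambda\git\Gamma_\lambda$ are points, so all centres have proper good moduli spaces.

We use the sum of a faithful representation of $H$ and the standard character of $\Gm$. Thus $\|(\lambda_0,c)\|^2=\|\lambda_0\|^2+c^2$. Given an integer $b$, we can choose $\chi$ so that, on $[\Lambda/\Gm]$,
\[
\ell((\lambda_0,c),E_P)=\deg E_P(\lambda_0^\flat)+bc .
\]

\smallskip
1) We show that, for $b$ large, the maximiser $\lambda=(\lambda_0,c)$ of any point of $[\Lambda/\Gm]$ has $c>0$. In particular no point is semistable. Let $(E,\phi)$ be the limit point, in the centre. It is still in $[\Lambda/\Gm]$. Here $E$ is a bundle for the centraliser $H_\lambda$ of $\lambda_0$, and $\phi$ has values in $V^\lambda$, on which $\lambda_0$ acts with weight $c$.

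If $\phi=0$, then $\gamma=(0,1)$ is a filtration, and~\eqref{eq:semistable} gives $b\le c$.

Assume $\phi\ne0$. Its generic value is in the null cone of $V^\lambda$ for $H_\lambda$. This is clear if $c\ne0$. For $c=0$ it follows from the finiteness of $V^\lambda\git H_\lambda\to V\git H$ (see~\cite{Luna}). We apply the theory of the instability flag (\cite{Kempf}; \cite{RR}, \S1) over the field $\C(C)$, over which $E$ is trivial. It gives a rational cocharacter $\beta$ of $H_\lambda$ and a reduction $E_Q$ to its parabolic subgroup, which extends to all of $C$, with the following properties.
\begin{itemize}
\item The section $\phi$ has values in the part of $V^\lambda$ of $\beta$-weight $\ge1$.
\item Its component of weight $1$ is not annihilated by some homogeneous polynomial $\psi$, of degree $n>0$, which is semi-invariant under the centraliser of $\beta$ in $H_\lambda$, with character $n\beta^\flat/\|\beta\|^2$.
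\item Up to conjugacy, $\beta$ belongs to a finite set which only depends on the weights of $V$.
\end{itemize}
Thus $\psi(\phi)$ is a non-zero section of $E_Q(n\beta^\flat/\|\beta\|^2)\otimes\omega^n$, and
\[
\deg E_Q(\beta^\flat)\ge-\|\beta\|^2\deg\omega\ge-R,
\]
where $R$ only depends on $C$, $V$ and the norm. Evaluating the character of $\psi$ on $\lambda_0$, we find $(\lambda_0,\beta)=c\|\beta\|^2$. Now $\gamma=(\beta,1)$ and $E_Q$ form a filtration of $(E,\phi)$, and~\eqref{eq:semistable} reads
\[
b-R\le c\,(\|\beta\|^2+1).
\]
Hence any $b>\max(R,0)$ is suitable.

\smallskip
2) It remains to find the finite chains of definition~\ref{def:proper}. Let $\lambda$ be a normalised maximiser, taken in a fixed maximal torus. The central cocharacters of $\Gamma_\lambda$ which act trivially on $V^\lambda$ form a lattice, whose rational span contains $\lambda$. Only finitely many such lattices occur. For $\gamma$ in this lattice, \eqref{eq:semistable} applies to $\gamma$ and $-\gamma$, so $(\lambda,\gamma)$ is a value of $\ell$ and has a bounded denominator. Hence $\|\lambda\|$ takes finitely many values below any bound.

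We prove, by induction on these values $\rho$, that a quasi-compact open $\mathcal U\subset\M_{\le\rho}$ is contained in an open subset of $\M_{\le\rho}$ which is a finite union of connected strata. Only finitely many connected strata of level $\rho$ meet $\mathcal U$; let $\mathcal W$ be their union. The set $\mathcal W\cup\M_{<\rho}$ is open, so it contains a quasi-compact open $\mathcal U'\supset\mathcal U\cup\mathcal W$. The induction hypothesis applied to $\mathcal U'\cap\M_{<\rho}$ gives an open set $\mathcal U''$. Then $\mathcal W\cup\mathcal U''=\mathcal U'\cup\mathcal U''$ is the required set. Ordering its strata by level and intersecting with $[\Lambda/\Gm]$, we obtain a chain of positive strata.
\end{proof}

\section{Formality of the endomorphism algebra}\label{sec:formal}

The following argument is that of~\cite{De} and~\cite{CH}, with an additional passage to the limit.

\begin{proposition}\label{prop:formal}
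Let $M$ be a complex on a stack $\X$ and $q$ the map from $\X$ to a point. Assume that $M$ is pure and that $q_*\hom(M,M)$ is pure of weight $0$. Then the conclusion of theorem~\ref{thm1} (ii) holds.
\end{proposition}
\begin{proof}
We write $\X$ as an increasing union of quasi-compact open substacks $\X_m$. The complexes $A_m=q_*(\hom(M,M)|_{\X_m})$ form a tower of associative algebras in the derived $\infty$-category of (ind-)mixed Hodge structures. Their complex realisations are the algebras $\REnd(M_\C|_{\X_m})$.

Deligne's splitting $V_\C=\bigoplus_wV^{(w)}$ of the weight filtration is an exact tensor functor from mixed Hodge structures to graded vector spaces. Hence the complex realisations form a tower of algebras with an additional grading, $\bigoplus_wA_m^{(w)}$. On the derived category of graded vector spaces we consider the t-structure whose non-positive part is defined by $H^n(A^{(w)})=0$ for $n>w$. It is compatible with the tensor product. Since $A_m$ has weights $\ge0$, it lies in the non-positive part. So the truncation is a morphism of towers of algebras
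\[
(A_m)_\C\to B_m=\bigoplus_wH^w(A_m^{(w)})[-w].
\]
The $B_m$ lie in the heart, so they form a tower of ordinary graded algebras, with differential $0$.

The map $H^n(A_m)_\C\to B_m^n$ is surjective, and its kernel is the part of weight $>n$. By definition~\ref{def:pure}, these kernels form a pro-zero system. The $B_m^n$ are finite dimensional, so they satisfy the Mittag-Leffler condition. Hence
\[
\REnd(M_\C)\simeq\operatorname{holim}\,(A_m)_\C\simeq\operatorname{holim}B_m\simeq\varprojlim B_m=:B
\]
is a graded algebra with differential $0$.

By~\cite{Ke}, the thick subcategory generated by $M_\C$ is equivalent, as a dg-category, to the category of perfect $B$-modules. This equivalence sends $L_\alpha$ to a module $e_\alpha B[n_\alpha]$, where $e_\alpha$ is an idempotent. The complexes of morphisms between such modules have differential $0$. So the full dg-subcategory formed by the $L_\alpha$ is quasi-equivalent to its cohomology. Passing to the triangulated categories they generate gives the result.
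\end{proof}

\section{Proof of theorems~\ref{thm1}, \ref{thm2} and~\ref{thm3}}\label{sec:end}

We denote the Verdier dual of $M$ by $\mathbf DM$. We have $SS(\mathbf DM)=SS(M)$, and the micro-support of an external product is contained in the product of the micro-supports.

\begin{proof}[Proof of theorem~\ref{thm1}]
Let $f:\X\times S\to\X\times\X\times S$ be given by the diagonal of $\X$, which is affine. The complex $F=\mathbf DM\boxtimes K$ is pure of weight $w$, and $f^!F\simeq\hom(p^*M,K)$. The covectors annihilated by ${}^tdf$ are those of the form $(\xi,-\xi,0)$. Hence $\Lambda_f(F)$ is a closed conic substack of $SS(M)\times S$, and it is $\Theta$-proper over $S$. Theorem~\ref{thm:main} gives (i). Part (ii) follows from (i), with $K=M$, and proposition~\ref{prop:formal}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm2}]
For the diagonal $f$ of $[X/G]$ and $F=\mathbf DM\boxtimes K$, the cone $\Lambda_f(F)$ is contained in $[SS(M)\cap SS(K)/G]$. So (i) follows from proposition~\ref{prop:finite} and theorem~\ref{thm:main}.

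Assume that there are finitely many orbits. Then $\Spec\O(X)^G$ is finite. A simple equivariant perverse sheaf is given by an orbit and an irreducible representation of a finite group of components. This is a summand of the regular representation, which defines a polarisable variation of Hodge structure. Hence all $L_\alpha$ are shifts of summands of $M_\C$, for one pure complex $M$ on $[X/G]$. By lemma~\ref{lem:orbits}, $SS(M)\subset\Nil_X$. So (i) and proposition~\ref{prop:formal} apply. Finally $\D^b_{G,c}(X')$ is the subcategory of $\D([X/G])$ generated by the simple perverse sheaves supported in $X'$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm3}]
The stack $T^*\Bun_G$ classifies pairs $(E,\phi)$ where $\phi$ is a section of $E(\mathfrak g^*)\otimes\omega$. So (i) is proposition~\ref{prop:curve} for the $G$-module $\mathfrak g^*$.

For (ii), the map $f$ is affine and of finite type, because $G/H$ is affine. The cone $\Lambda_f(M)$ consists of pairs $(E,\phi)$, where $E$ is an $H$-bundle and $\phi$ a section of $E(\mathfrak h^\perp)\otimes\omega$ whose values are nilpotent in $\mathfrak g^*$. By theorem~\ref{thm:main} and proposition~\ref{prop:curve}, it is enough to see that a nilpotent element $\xi\in\mathfrak h^\perp$ is in the null cone of $H$.

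Let $\mathcal B$ be the flag variety of $G$. Then $\xi$ is the image of a covector $\eta$ by the moment map $T^*\mathcal B\to\mathfrak g^*$, and $\eta$ is conormal to an $H$-orbit. Since $H$ is spherical, it has finitely many orbits in $\mathcal B$. A homogeneous $H$-invariant polynomial of positive degree on $\mathfrak h^\perp$ extends to such a polynomial on $\mathfrak g^*$, because $H$ is reductive. Its inverse image on $T^*\mathcal B$ vanishes at $\eta$, by lemma~\ref{lem:orbits}. So the polynomial vanishes at $\xi$, and the theorem is proved.
\end{proof}

\end{document}
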